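\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathcal N}
\newcommand{\I}{\mathcal I}
\newcommand{\np}{\nabla^\perp}

\begin{document}

\title{Runge approximation and Dirichlet boundary control of steady Navier--Stokes flows in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study which steady two-dimensional Navier--Stokes flows can be produced in an interior region by time-independent Dirichlet data supported on a small part of the boundary. We prove approximate controllability at every Reynolds number: any steady flow defined near a compact subset that does not disconnect the domain is a limit of steady flows satisfying the no-slip condition on the uncontrolled wall. The main step is a nonlinear Runge theorem. Every steady flow near a compact set with connected complement can be approximated by steady flows in the whole plane, and the topological condition is necessary. No smallness or nondegeneracy is assumed. The proof uses a large oscillating potential flow that is negligible near the target and carries prescribed vorticity toward it from far away. We also give applications to velocity tracking and to the existence of a universal steady flow.
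\end{abstract}

\section{Introduction}

A basic question in flow control is which velocity fields can be created inside a container by acting on its wall. Optimal Dirichlet control of the stationary Navier--Stokes equations has been studied for a long time; see, e.g., \cite{GHS,RK}. That theory provides minimizers, optimality systems and numerical methods, but it does not say how small the tracking error can be made. This is a question of approximate controllability. For the evolution equations it was raised by Lions \cite{Lions}, and the main tool for large data has been Coron's return method \cite{Coron,CMS}, in which a large potential flow acts during a short time. The stationary equations offer no time scale to exploit. Moreover, they are elliptic, so a target that can be approximated in an open set must solve the equations there. The question becomes whether local solutions are limits of global ones, as in Runge's theorem for holomorphic functions.

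For linear elliptic equations this is well understood. By the work of Lax \cite{Lax} and Malgrange \cite{Malgrange}, the Runge property follows by duality from unique continuation. Unique continuation for the Stokes system was studied in \cite{FL}, and Runge approximation by steady Stokes flows was used for Lagrangian controllability in \cite{GH}. A Runge theorem for Beltrami fields, which solve a linear equation, is a key step in the construction of knotted steady Euler flows in \cite{EP}.

Much less is known for nonlinear equations. The approximating solutions must in general become very large away from the target, where a superlinear term can no longer be treated as a perturbation. The property may simply fail: the equation $\Delta v=v^3$ has many local solutions and no nonzero entire solution \cite{Keller}. Positive results are available near a given global solution, through the linearized equation \cite{JNS}, and for some geometric equations, such as those for instantons \cite{Donaldson} and minimal surfaces \cite{AFL}. To our knowledge, the Runge property and the approximate controllability of the stationary Navier--Stokes equations have remained open for general data in every dimension.

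In this work we settle both questions in the plane. We now formulate them precisely.

We identify $\R^2$ with $\mathbb C$, write $B_R$ for the open disc of radius $R$ centered at the origin, and use bold letters for vector fields. We set $\np=(-\partial_2,\partial_1)$ and $s_-=\max\{-s,0\}$, and $1_A$ denotes the indicator function of a set $A$. Let $\Omega\subset\R^2$ be a bounded Lipschitz domain. Let $\Gamma_c$ be a nonempty relatively open subset of the outer component of $\partial\Omega$. The state equation is
\begin{equation}\label{state}
\begin{aligned}
-\nu\Delta\bm y+(\bm y\cdot\nabla)\bm y+\nabla p&=\bm 0&&\text{in }\Omega,\\
\nabla\cdot\bm y&=0&&\text{in }\Omega,\\
\bm y&=\bm u&&\text{on }\partial\Omega,
\end{aligned}
\end{equation}
where the control $\bm u\in\bm H^{1/2}(\partial\Omega)$ vanishes outside $\Gamma_c$. Let $K$ be a compact set, and let $\bm y_d$ solve the first two equations of \eqref{state} in a neighborhood of $K$. We ask the following.
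\begin{enumerate}
\item[(Q1)] If $\R^2\setminus K$ is connected, is $\bm y_d$ a limit on $K$ of steady flows defined in all of $\R^2$?
\item[(Q2)] If $K\subset\Omega$ and $\Omega\setminus K$ is connected, is $\bm y_d$ a limit on $K$ of solutions of \eqref{state}?
\end{enumerate}
We prove that both answers are positive, for every $\nu>0$, every $\bm y_d$, and in every $C^k$ norm.

The idea is to enclose $K$ in a lemniscate $D=\{|P|<1\}$, where $P$ is a complex polynomial, and to superpose the potential flow $\nabla\operatorname{Re}P^N$ with $N$ large. This flow tends to zero inside $D$. Outside $D$ it consists of many thin, fast jets, directed alternately inward and outward. The incoming jets carry vorticity from a distant boundary to $\partial D$ almost unchanged. We can therefore prescribe the vorticity on $\partial D$ while keeping it \emph{bounded} everywhere. All the growth required by Runge approximation is then placed in the irrotational part of the velocity, whose self-interaction is absorbed by the pressure. The use of a large potential flow is inspired by \cite{Coron}. We also use Boussinesq's observation that advection--diffusion by a potential flow is conformally invariant; see \cite{Bazant}.

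Section~\ref{S2} contains the notion of solution and some preliminary results. In Section~\ref{S3} we solve the equations near the target with a small force. In Section~\ref{S4} we analyze the transport of vorticity by the potential flow. The Runge theorem, Theorem~\ref{main}, is proved in Section~\ref{S5}. In Section~\ref{S6} we deduce the controllability result, Theorem~\ref{control}, and give some examples.

\begin{remark}
Replacing $(\bm y,p)$ by $(\bm y/\nu,p/\nu^2)$ reduces the equations to the case $\nu=1$. Since our results hold for targets of any size, we take $\nu=1$ from now on.
\end{remark}

\begin{remark}
We construct a control together with a corresponding steady state. We do not claim that this state is unique or dynamically stable, and we do not estimate the size of the control. The proof uses that the vorticity is a scalar, and the three-dimensional problem remains open.
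\end{remark}

\section{Preliminary results}\label{S2}

To treat (Q1) and (Q2) together, we allow an obstacle. Throughout, $O\subset\R^2$ is a compact set, possibly empty, with connected complement.

\begin{definition}\label{defflow}
Let $G\supset O$ be open. A field $\bm y\in\bm H^1_{\rm loc}(G)$ is a \emph{steady flow in $G$ past $O$} if $\nabla\cdot\bm y=0$, $\bm y=\bm 0$ a.e.\ on $O$, and
\[
\int_G\nabla\bm y:\nabla\bm v+((\bm y\cdot\nabla)\bm y)\cdot\bm v=0
\]
for every compactly supported, divergence-free $\bm v\in\bm H^1(G)$ that vanishes a.e.\ on $O$. If $O=\emptyset$, we speak of a steady flow in $G$.
\end{definition}

By de Rham's theorem, such a field solves the Navier--Stokes equations in $G\setminus O$ with a single-valued pressure. If $O$ is the closure of a Lipschitz open set, it is the usual weak solution with the no-slip condition on $\partial O$.

Steady flows are smooth in $G\setminus O$ \cite[Chapter IX]{Galdi}, and hence real analytic there, as are all smooth solutions of analytic elliptic systems \cite[Chapter 6]{Morrey}. An $\bm H^1_{\rm loc}(G)$ limit of steady flows is a steady flow. By interior estimates, the convergence then holds in every $C^k$ norm on compact subsets of $G\setminus O$.

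Suppose the components of $G$ are simply connected. Then $\bm y=\np\psi$, the vorticity is $\Delta\psi$, and the test fields are $\bm v=\np\eta$. Here $\eta\in H^2(G)$ has compact support and $\nabla\eta=\bm 0$ a.e.\ on $O$. The equation in Definition~\ref{defflow} becomes
\begin{equation}\label{weak}
\langle\N(\psi),\eta\rangle:=\int_G\Delta\psi\,(\Delta\eta+\np\psi\cdot\nabla\eta)=0 .
\end{equation}
For $\psi\in H^4_{\rm loc}$ we have $\N(\psi)=\Delta^2\psi-\np\psi\cdot\nabla\Delta\psi$.

The next estimate is independent of the drift. Estimates of this type are known, see, e.g., \cite{BKNR}; we include the proof because we need the dependence on the area.

\begin{lemma}\label{drift}
Let $G$ be a bounded Lipschitz domain, let $\bm b\in\bm L^\infty(G)$ be divergence-free, and let $F\in L^2(G)$. For any Dirichlet data in $H^{1/2}(\partial G)\cap L^\infty(\partial G)$, the equation $\Delta z-\bm b\cdot\nabla z=F$ has a unique solution $z\in H^1(G)$, and
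\[
\|z\|_{L^\infty(G)}\leqslant\|z\|_{L^\infty(\partial G)}+C|G|^{1/2}\|F\|_{L^2(G)},
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
The drift term is skew-symmetric on $H^1_0(G)$, so the Lax--Milgram theorem gives existence and uniqueness. For $k\geqslant k_0:=\|z\|_{L^\infty(\partial G)}$ set $z_k=(z-k)_+$ and $\mu(k)=|\{z>k\}|$. Testing with $z_k$ gives $\|\nabla z_k\|_{L^2}^2\leqslant\|F\|_{L^2}\|z_k\|_{L^2}$. Also,
\[
\|z_k\|_{L^2}\leqslant C\|\nabla z_k\|_{L^1}\leqslant C\mu(k)^{1/2}\|\nabla z_k\|_{L^2}.
\]
Hence $m(k):=\|z_k\|_{L^1}\leqslant C\|F\|_{L^2}\,\mu(k)^{3/2}$. Since $m'=-\mu$ a.e., the function $m$ vanishes for
\[
k\geqslant k_0+C\|F\|_{L^2}^{2/3}m(k_0)^{1/3}.
\]
The last term is at most $C|G|^{1/2}\|F\|_{L^2}$. The same argument applies to $-z$.
\end{proof}

We also need Hilbert's lemniscate theorem.

\begin{theorem}[{\cite[Theorem 5.5.8]{Ransford}}]\label{hilbert}
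Let $K$ be a nonempty compact set with connected complement, and let $G$ be a bounded neighborhood of $K$. There is a nonconstant polynomial $P$ such that $K\subset\{|P|<1\}$ and $\{|P|\leqslant1\}\subset G$.
\end{theorem}

We now fix the setting for Sections~\ref{S3}--\ref{S5}. Let $K\supset O$ be a nonempty compact set with connected complement, and let $\bm y_d$ be a steady flow past $O$ in a bounded open set $G\supset K$. Choose $P$ as in Theorem~\ref{hilbert}. After multiplying $P$ by a constant close to $1$, we may assume that no critical value of $P$ has modulus $1$. Put $D_\tau=\{|P|<e^\tau\}$. By the maximum principle, the components of $D_\tau$ are simply connected and $\R^2\setminus\overline{D_\tau}$ is connected. We write
\[
D=D_0,\qquad U=D_a,\qquad B=D_S .
\]
Here $a>0$ is so small that $D_{2a}\subset G$, and $S>a$ is any number so large that $B$ contains all critical points of $P$. Then $\partial D$ is smooth and $B$ is a smooth simply connected domain. Let $\psi_d$ be a stream function of $\bm y_d$ in $D_{2a}$.

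For $\theta\in L^4(B)$, let $\I\theta=(2\pi)^{-1}\log|\cdot|*(1_B\theta)$. Then $\Delta\I\theta=\theta$ in $B$, and
\begin{equation}\label{pot}
\|\I\theta\|_{C^{1,1/2}(\overline B)}\leqslant C\|\theta\|_{L^4(B)} .
\end{equation}
The velocity induced in $D$ by bounded vorticity outside $D$ can be cancelled, up to a small error, by a polynomial potential flow.

\begin{lemma}\label{poly}
For every $\delta>0$ there is a bounded linear map $\Pi$ from $L^1(B)$ into a finite-dimensional space of harmonic polynomials such that
\[
\|\I(1_{B\setminus D}\,\theta)-\Pi\theta\|_{C^1(\overline D)}\leqslant\delta\|\theta\|_{L^\infty(B)}\qquad\forall\theta\in L^\infty(B).
\]
\end{lemma}

\begin{proof}
By \eqref{pot}, there is $\tau\in(0,S)$ such that $\|\I(1_{D_\tau\setminus D}\theta)\|_{C^1(\overline D)}\leqslant\frac\delta2\|\theta\|_{L^\infty}$. For $x'\in\overline B\setminus D_\tau$, the function $k_{x'}=(2\pi)^{-1}\log|\cdot-x'|$ is the real part of a holomorphic function in $D_\tau$. By Runge's theorem it is a limit in $C^1(\overline D)$ of harmonic polynomials. Moreover, $x'\mapsto k_{x'}$ is continuous into $C^1(\overline D)$. By compactness, we can split $B\setminus D_\tau$ into finitely many Borel sets $E_i$ and find harmonic polynomials $p_i$ with
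\[
\|k_{x'}-p_i\|_{C^1(\overline D)}\leqslant\frac{\delta}{2|B|}\qquad\forall x'\in E_i .
\]
Take $\Pi\theta=\sum_ip_i\int_{E_i}\theta$.
\end{proof}

\section{Steady flows near the target}\label{S3}

The linearization at $\bm y_d$ need not be invertible. We remove its cokernel by finitely many forces supported outside $\overline D$, a standard device in control theory. Let
\[
V=\{\eta\in H^2_0(U):\ \nabla\eta=\bm 0\text{ a.e.\ on }O\}.
\]

\begin{lemma}\label{inner}
There exist $r_0>0$, a finite-dimensional space $Z\subset C_c^\infty(U\setminus\overline D)$, and continuous maps $f\mapsto\varphi(f)\in\psi_d+V$ and $f\mapsto z(f)\in Z$, defined for $\|f\|_{L^2(U)}\leqslant r_0$, such that
\begin{gather}
\langle\N(\varphi(f)),\eta\rangle=\int_U(f+z(f))\,\eta\qquad\forall\eta\in V,\label{innereq}\\
\|\varphi(f)-\psi_d\|_{H^2(U)}+\|z(f)\|_{L^2(U)}\leqslant C\|f\|_{L^2(U)}.\label{innerest}
\end{gather}
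For each $\kappa_0\in C_c^\infty(U\setminus O)$, the map $f\mapsto\kappa_0\varphi(f)$ is continuous and bounded with values in $H^4(\R^2)$.
\end{lemma}

\begin{proof}
The map $\phi\mapsto\N(\psi_d+\phi)$ is smooth from $V$ to $V'$ and vanishes at $\phi=0$. Its derivative at $0$ is given by
\[
\langle\mathcal L\phi,\eta\rangle=\int_U\Delta\phi\,\Delta\eta+\Delta\phi\,\np\psi_d\cdot\nabla\eta+\Delta\psi_d\,\np\phi\cdot\nabla\eta .
\]
The first term is coercive. The other two define compact operators, because $H^2_0(U)$ embeds compactly in $W^{1,4}_0(U)$. Thus $\mathcal L$ is Fredholm, and the annihilator $V_0\subset V$ of its range is finite-dimensional.

Suppose $\eta\in V_0$ vanishes in $U\setminus\overline D$. Testing with $\phi\in C_c^\infty(U\setminus O)$ shows that $\eta$ solves, in $U\setminus O$, a linear equation with principal part $\Delta^2$ and analytic coefficients. Hence $\eta$ is analytic in $U\setminus O$. Every component of $U\setminus O$ meets $U\setminus\overline D$, since each of its points can be joined to infinity in $\R^2\setminus O$. Therefore $\eta=0$ in $U\setminus O$. It follows that $\nabla\eta=\bm 0$ a.e.\ in $U$, and so $\eta=0$.

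Consequently, there is a finite-dimensional $Z\subset C_c^\infty(U\setminus\overline D)$ to which no nonzero element of $V_0$ is orthogonal. The map $(\phi,z)\mapsto\mathcal L\phi-z$ from $V\times Z$ to $V'$ is then onto. We restrict it to the orthogonal complement of its kernel and apply the inverse function theorem. This gives \eqref{innereq} and \eqref{innerest}.

Finally, $\varphi=\varphi(f)$ satisfies
\[
\Delta^2\varphi=\nabla\cdot(\Delta\varphi\,\np\varphi)+f+z(f)\qquad\text{in }U\setminus O .
\]
We use interior estimates three times. First, $\Delta\varphi\,\np\varphi\in\bm L^{3/2}_{\rm loc}$ gives $\varphi\in W^{3,3/2}_{\rm loc}$, so $\nabla\varphi$ is locally bounded. Next, $\Delta\varphi\,\np\varphi\in\bm L^2_{\rm loc}$ gives $\varphi\in H^3_{\rm loc}$. Then $\np\varphi\cdot\nabla\Delta\varphi\in L^2_{\rm loc}$ gives $\varphi\in H^4_{\rm loc}$. Each step is bounded and continuous in $f$.
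\end{proof}

\section{Transport of vorticity by a strong potential flow}\label{S4}

For $N\in\mathbb N$ define
\[
\psi_N=-\operatorname{Im}P^N,\qquad\bm\sigma_N=\np\psi_N=\nabla\operatorname{Re}P^N .
\]
The function $\psi_N$ is harmonic, and it tends to zero with all its derivatives on compact subsets of $D$.

We transfer boundary data from $\partial D$ to $\partial B$ along the curves on which $\arg P$ is constant. Let $\Sigma_D\subset\partial D$ and $\Sigma_B\subset\partial B$ be the finite sets of points at which $P$ has the same argument as some nonzero critical value. For $x\in\partial D\setminus\Sigma_D$, the segment from $P(x)$ to $e^SP(x)$ has a unique lift by $P$ that starts at $x$. Denote its endpoint by $\gamma(x)$. The segment can also be lifted from its other end, so
\[
\gamma:\partial D\setminus\Sigma_D\to\partial B\setminus\Sigma_B
\]
is a diffeomorphism. Choose $m_N\in C_c^\infty(\partial B\setminus\Sigma_B)$ with $0\leqslant m_N\leqslant1$ and $m_N=1$ at distance at least $1/N$ from $\Sigma_B$. Set
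\[
T_N\zeta=m_N\cdot(\zeta\circ\gamma^{-1}).
\]
For fixed $N$, this is a bounded map from $H^1(B)$ to $H^{1/2}(\partial B)$. It does not increase the maximum norm.

Given a bounded divergence-free field $\bm b$ in $B$ and $\zeta\in H^2(B)$, let $\omega\in H^1(B)$ solve
\begin{equation}\label{omega}
\begin{aligned}
\Delta\omega-(\bm b+\bm\sigma_N)\cdot\nabla\omega&=1_D(\Delta\zeta-\bm b\cdot\nabla\zeta)&&\text{in }B,\\
\omega&=T_N\zeta&&\text{on }\partial B .
\end{aligned}
\end{equation}
Then $\omega\in H^2_{\rm loc}(B)$. We put $\theta_N(\bm b,\zeta)=\omega-\zeta$. This function satisfies
\begin{equation}\label{thetaeq}
\Delta\theta-(\bm b+\bm\sigma_N)\cdot\nabla\theta=\bm\sigma_N\cdot\nabla\zeta\qquad\text{in }D .
\end{equation}

The following theorem is the goal of this section.

\begin{theorem}\label{transport}
Let $C_0,\Lambda>0$. Consider all pairs $(\bm b,\zeta)$ as above with
\[
\|\zeta\|_{H^2(B)}\leqslant C_0,\qquad\|\bm b\|_{\bm L^\infty(D)}\leqslant C_0,\qquad\|\bm b\|_{\bm L^\infty(B)}\leqslant\Lambda .
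\]
\begin{enumerate}
\item[(a)] We have $\|\theta_N(\bm b,\zeta)\|_{L^\infty(B)}\leqslant C_1$, where $C_1$ is independent of $N$ and $\Lambda$.
\item[(b)] For every open $A\Subset D$, uniformly over these pairs,
\[
\|\theta_N(\bm b,\zeta)\|_{L^4(D)}+\|\theta_N(\bm b,\zeta)\|_{H^2(A)}\to0\qquad\text{as }N\to\infty .
\]
\end{enumerate}
\end{theorem}

\subsection{A barrier}

We first work in the variable $W=P^N$, in which the potential flow becomes uniform. Write
\[
W=X+iY=re^{i\vartheta},\qquad\ell=\log(e+r).
\]
Let $E(W)=e^{X/2}K_0(r/2)$, where $K_0$ is the modified Bessel function. This is the Oseen fundamental solution: $(\Delta-\partial_X)E=-2\pi\delta_0$. The standard asymptotics of $K_0$ and $K_0'$ give
\begin{equation}\label{Ebounds}
|E-(\log r)_-|\leqslant C,\qquad r|\nabla E|\leqslant C(1+r).
\end{equation}

\begin{lemma}\label{cell}
There exists $g\in C^\infty(\mathbb C\setminus\{0\})$ such that
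\[
|g|\leqslant C\ell^{1/2},\qquad|\nabla g|\leqslant C,\qquad(\Delta-\partial_X)g\leqslant-\frac{|\sin\vartheta|+\ell^{-1/2}}{r}.
\]
\end{lemma}

\begin{proof}
Choose $g_1\in C^\infty(\mathbb C\setminus\{0\})$ with $g_1=-r$ for $r\leqslant1/2$ and $g_1=\lambda\cos\vartheta$ for $r\geqslant e$, where $\lambda=(\log r)^{1/2}$. For $r\leqslant1/2$,
\[
(\Delta-\partial_X)g_1=-\frac1r+\cos\vartheta\leqslant-\frac1{2r}.
\]
For $r\geqslant e$ we have $\Delta g_1=O(\lambda/r^2)$ and
\[
r\,\partial_Xg_1=\frac{\cos^2\vartheta}{2\lambda}+\lambda\sin^2\vartheta\geqslant\frac1{2\lambda}+\frac\lambda2\sin^2\vartheta\geqslant\frac1{4\lambda}+\frac{|\sin\vartheta|}{\sqrt2}.
\]
Since $\lambda^2\leqslant\ell$, the function $8g_1$ satisfies the required differential inequality outside some annulus $1/2\leqslant r\leqslant R_1$. Take $\varrho\in C_c^\infty(\mathbb C)$ nonnegative and sufficiently large on this annulus. By \eqref{Ebounds}, both $E*\varrho$ and its gradient $E*\nabla\varrho$ are bounded, and $(\Delta-\partial_X)(E*\varrho)=-2\pi\varrho$. Hence $g=8g_1+E*\varrho$ has the stated properties.
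\end{proof}

Next we use the coordinates $s+it=\log P$. For $\rho>0$ and $t_0\in\R$ let
\begin{gather*}
Q_\rho=(-\rho,S)\times(t_0-\rho,t_0+\rho),\qquad h_N=e^{Ns}\cos Nt,\\
w=(t-t_0)^2-2s_-^2+4\rho s_- .
\end{gather*}
The function $w$ is nonnegative on $\overline{Q_\rho}$ and vanishes at $(0,t_0)$. It is at least $\rho^2$ on the three sides of $Q_\rho$ other than $\{s=S\}$.

\begin{lemma}\label{barrier}
For each $\Lambda'>0$ there exist $\rho_0>0$, $N_0$ and numbers $\varepsilon_N\to0$ with the following property. Let $\rho\leqslant\rho_0$, $N\geqslant N_0$ and $|\bm\beta|\leqslant\Lambda'$. Suppose $v\in H^1(Q_\rho)$ satisfies
\[
Lv:=\Delta v-(\nabla h_N+\bm\beta)\cdot\nabla v=0,\qquad|v|\leqslant M\ \text{ in }Q_\rho,\qquad|v|\leqslant m\ \text{ on }\{s=S\}.
\]
Then $|v|\leqslant m+M\rho^{-2}(w+\varepsilon_N)$ in $Q_\rho$.
\end{lemma}

\begin{proof}
Let $\rho\leqslant1/8$ and $W=e^{N(s+it)}$, so that $r=e^{Ns}$, $\vartheta=Nt$ and $\ell\leqslant2+NS$ in $Q_\rho$. Define the $C^{1,1}$ function
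\[
w_N=(t-t_0)^2-2s_-^2+N^{-1}(4\rho E+g)(W).
\]
By \eqref{Ebounds} and Lemma~\ref{cell},
\[
|w_N-w|\leqslant\frac{\varepsilon_N}2:=\frac{C(2+NS)^{1/2}}N .
\]

Since $\nabla h_N=Nr(\cos\vartheta,-\sin\vartheta)$, we have
\[
L\big((t-t_0)^2-2s_-^2\big)\leqslant2-4\cdot1_{\{s<0\}}+2\rho Nr|\sin\vartheta|+4\rho Nr\,1_{\{s<0\}}+6\rho\Lambda'.
\]
For any smooth function $\mathcal F$ of $W$, conformal invariance gives
\[
L\big(N^{-1}\mathcal F(W)\big)\leqslant Nr^2(\Delta_W-\partial_X)\mathcal F+\Lambda'r|\nabla_W\mathcal F| .
\]
We apply this to $\mathcal F=4\rho E+g$ and add the two inequalities. Using \eqref{Ebounds} and Lemma~\ref{cell}, we obtain
\[
Lw_N\leqslant2-4\cdot1_{\{s<0\}}+C\Lambda'\rho+r\big(C\Lambda'+4\rho N1_{\{s<0\}}-N\ell^{-1/2}\big).
\]
Choose $\rho_0\leqslant1/8$ with $C\Lambda'\rho_0\leqslant2$. If $s<0$, then $r<1$ and $\ell^{-1/2}\geqslant3/4$, so
\[
Lw_N\leqslant r(C\Lambda'-N/4).
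\]
If $s>0$, then $r>1$, so
\[
Lw_N\leqslant r\big(4+C\Lambda'-N(2+NS)^{-1/2}\big).
\]
Hence $Lw_N\leqslant0$ a.e.\ for large $N$.

The supersolution $m+M\rho^{-2}(w_N+\varepsilon_N/2)$ dominates $|v|$ on $\partial Q_\rho$. The weak maximum principle \cite[Theorem 8.1]{GT} completes the proof.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem~\ref{transport}]
The right-hand side of \eqref{omega} is bounded in $L^2(B)$ in terms of $C_0$ alone, and $\|\zeta\|_{C^{1/2}(\overline B)}\leqslant CC_0$. Thus (a) follows from Lemma~\ref{drift}.

For (b), take $N_j\to\infty$ and admissible pairs $(\bm b_j,\zeta_j)$, and let $\omega_j$ and $\theta_j$ be the corresponding solutions. It suffices to prove convergence to zero along a subsequence. For $A\Subset A'\Subset D$, equation \eqref{thetaeq} and interior estimates give
\begin{equation}\label{interior}
\|\theta_j\|_{H^2(A)}\leqslant C\big(\|\theta_j\|_{L^2(A')}+\|\bm\sigma_{N_j}\cdot\nabla\zeta_j\|_{L^2(A')}\big),
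\end{equation}
with $C$ independent of $j$. The last term tends to zero. Along a subsequence, $\theta_j\to\theta_*$ locally uniformly and in $H^1_{\rm loc}(D)$, and $\bm b_j\to\bm b_*$ weakly-$*$ in $\bm L^\infty(D)$. The limits satisfy
\begin{equation}\label{limit}
\Delta\theta_*=\bm b_*\cdot\nabla\theta_*,\qquad\nabla\cdot\bm b_*=0,\qquad|\theta_*|\leqslant C_1\qquad\text{in }D .
\end{equation}

We claim that $\theta_*(x)\to0$ as $x\to x_0$, for each $x_0\in\partial D\setminus\Sigma_D$. Write $P(x_0)=e^{it_0}$. For small $\rho$, no nonzero critical value has its argument in $[t_0-\rho,t_0+\rho]$. Hence the branch of the inverse of $\log P$ that sends $it_0$ to $x_0$ is conformal near $\overline{Q_\rho}$. It maps $Q_\rho$ onto a domain $\widetilde Q_\rho\subset B$ of area at most $C\rho$, and it maps the side $\{s=S\}$ into $\partial B\setminus\Sigma_B$. Here and below, $C$ may depend on $x_0$, but not on $\rho$ or $j$.

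Let $z_j\in H^1_0(\widetilde Q_\rho)$ solve the differential equation in \eqref{omega}. By Lemma~\ref{drift}, $|z_j|\leqslant C\rho^{1/2}$. In the coordinates $(s,t)$, the function
\[
v_j=\omega_j-z_j-\zeta_j(x_0)
\]
satisfies $Lv_j=0$ with $N=N_j$ and a drift $\bm\beta_j$ that is bounded independently of $j$ and $\rho$. We have $|v_j|\leqslant C$ by (a). For large $j$, the cutoff $m_{N_j}$ equals $1$ on the side $\{s=S\}$. There $\omega_j(S,t)=\zeta_j(0,t)$, and so $|v_j|\leqslant C\rho^{1/2}$.

Lemma~\ref{barrier} and the H\"older continuity of $\zeta_j$ now give, for small $\rho$ and large $j$,
\[
|\theta_j|\leqslant C\rho^{1/2}+C\rho^{-2}(w+\varepsilon_{N_j})\qquad\text{in }\widetilde Q_\rho\cap D .
\]
We let $j\to\infty$, then $x\to x_0$, and then $\rho\to0$. This proves the claim.

It remains to remove the finite set $\Sigma_D$. Take Lipschitz cutoffs $0\leqslant\eta_k\leqslant1$ that vanish near $\Sigma_D$, with $\eta_k\to1$ off $\Sigma_D$ and $\|\nabla\eta_k\|_{L^2}\to0$. For $\epsilon>0$ put $q=(\theta_*-\epsilon)_+$. By the claim, $\eta_k^2q$ has compact support in $D$. Testing \eqref{limit} with this function gives
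\[
\int_D\eta_k^2|\nabla q|^2=-2\int_D\eta_kq\,\nabla\eta_k\cdot\nabla q+\int_D\eta_kq^2\,\bm b_*\cdot\nabla\eta_k .
\]
Therefore
\[
\int_D\eta_k^2|\nabla q|^2\leqslant C\big(\|\nabla\eta_k\|_{L^2}^2+\|\nabla\eta_k\|_{L^1}\big)\to0 .
\]
Thus $q$ is constant on each component of $D$, and the constant is zero by the claim. The same argument applies to $-\theta_*$, so $\theta_*=0$. By (a) and dominated convergence, $\theta_j\to0$ in $L^4(D)$. Estimate \eqref{interior} then gives convergence in $H^2(A)$.
\end{proof}

\section{Runge approximation for steady flows}\label{S5}

Our answer to (Q1), which also allows obstacles, is the following.

\begin{theorem}\label{main}
Let $O\subset K\subset\R^2$ be compact sets with connected complements. Let $\bm y_d$ be a steady flow past $O$ in a neighborhood of $K$. Then there exist an open set $K'\supset K$ and steady flows $\bm y_j$ in $\R^2$ past $O$ such that
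\[
\bm y_j\to\bm y_d\qquad\text{in }\bm H^1(K').
\]
The convergence holds in every $C^k$ norm on compact subsets of $K'\setminus O$.
\end{theorem}

We first construct the approximation in a bounded domain. We use the setting of Section~\ref{S2} and fix an open set $K'$ with $K\subset K'\Subset D$. Note that $K'$ does not depend on $S$, and that $B=D_S$ contains any given disc when $S$ is large.

\begin{proposition}\label{bounded}
For every $\varepsilon>0$ there is a steady flow $\bm y$ in $B$ past $O$ with $\|\bm y-\bm y_d\|_{\bm H^1(K')}<\varepsilon$.
\end{proposition}

\begin{proof}
We apply Schauder's theorem to a force $f$ and a correction $\chi$ of the stream function.

\emph{Step 1: the map.} Choose $\kappa\in C^\infty(\R^2;[0,1])$ that vanishes near $O$ and equals $1$ outside a compact subset of $D$. If $O=\emptyset$, take $\kappa=1$. Let
\[
A=\overline{\{0<\kappa<1\}},\qquad D_\kappa=\overline D\cap\operatorname{supp}\kappa .
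\]
Choose $\kappa_0\in C_c^\infty(U\setminus O)$ equal to $1$ near $D_\kappa$. Also fix smooth open sets $A_1\Subset A_2\Subset D$ with $A\cup\overline{K'}\subset A_1$.

Let $0<r\leqslant r_0$, $0<\delta\leqslant1$ and $\Lambda_1>0$. Denote by $\mathcal C$ the set of pairs $(f,\chi)\in L^2(D_\kappa)\times C^1(\overline B)$ with
\[
\|f\|_{L^2(D_\kappa)}\leqslant r,\qquad\|\chi\|_{C^1(\overline D)}\leqslant\delta,\qquad\|\chi\|_{C^{1,1/2}(\overline B)}\leqslant\Lambda_1 .
\]
This set is nonempty, closed and convex. We extend $f$ by zero. For $(f,\chi)\in\mathcal C$ define
\begin{gather*}
\varphi=\varphi(f),\qquad\Phi=\kappa_0\varphi,\qquad\bm b=\np(\Phi+\chi),\qquad\zeta=\Delta\Phi,\\
\theta=\theta_N(\bm b,\zeta),\qquad\chi'=\I\theta-\Pi\theta,\qquad\xi=\chi'+\psi_N ,
\end{gather*}
where $\Pi$ is an operator from Lemma~\ref{poly}, to be chosen below. Note that $\Delta\xi=\theta$ in $B$. Finally, set
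\begin{equation}\label{fprime}
f'=\begin{cases}
-\Delta^2(\kappa\xi)+\np\Phi\cdot\nabla\Delta(\kappa\xi)+\np(\kappa\xi)\cdot\nabla\Delta(\Phi+\kappa\xi)&\text{on }A,\\[2pt]
\kappa\,\np\chi'\cdot\nabla\Delta\Phi&\text{on }D\setminus A .
\end{cases}
\end{equation}
The expression on $A$ equals $\N(\Phi)-\N(\Phi+\kappa\xi)$. The function $f'$ vanishes outside $D_\kappa$. We consider the map $\mathcal T(f,\chi)=(f',\chi')$.

\emph{Step 2: choice of the parameters.} By Lemma~\ref{inner}, $\Phi$ is bounded in $H^4$. Hence $\|\zeta\|_{H^2(B)}$ and $\|\bm b\|_{\bm L^\infty(D)}$ are bounded by a constant $C_0$ that is independent of $r$, $\delta$, $\Lambda_1$ and $N$. Theorem~\ref{transport}(a) gives $\|\theta\|_{L^\infty(B)}\leqslant C_1$, with $C_1$ independent of the same parameters.

Given $\delta$, choose $\Pi$ by Lemma~\ref{poly} so that
\[
\|\I(1_{B\setminus D}\theta)-\Pi\theta\|_{C^1(\overline D)}\leqslant\delta/2\qquad\text{whenever }\|\theta\|_{L^\infty(B)}\leqslant C_1 .
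\]
By \eqref{pot}, we can then choose $\Lambda_1$ so that $\|\I\theta-\Pi\theta\|_{C^{1,1/2}(\overline B)}\leqslant\Lambda_1$ for all such $\theta$. This fixes a bound $\Lambda$ for $\|\bm b\|_{\bm L^\infty(B)}$. By Theorem~\ref{transport}(b) and \eqref{pot}, we can finally choose $N$ so large that, for all $(f,\chi)\in\mathcal C$,
\[
\|\I(1_D\theta)\|_{C^1(\overline D)}\leqslant\delta/2,\qquad\|\theta\|_{H^2(A_2)}+\|\psi_N\|_{H^4(A_1)}\leqslant\delta .
\]

It follows that $\|\chi'\|_{C^1(\overline D)}\leqslant\delta$ and $\|\chi'\|_{C^{1,1/2}(\overline B)}\leqslant\Lambda_1$. Since $\Delta\chi'=\theta$, interior estimates give
\begin{equation}\label{xi}
\|\xi\|_{H^4(A_1)}\leqslant C\big(\|\theta\|_{H^2(A_2)}+\|\chi'\|_{L^\infty(D)}\big)+\|\psi_N\|_{H^4(A_1)}\leqslant C\delta .
\end{equation}
By \eqref{fprime}, $\|f'\|_{L^2}\leqslant C_2\delta$, where $C_2$ is independent of $r$, $\delta$, $\Lambda_1$ and $N$. Thus $\mathcal T$ maps $\mathcal C$ into itself if $C_2\delta\leqslant r$. The parameters are chosen in the order $r,\delta,\Pi,\Lambda_1,N$.

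\emph{Step 3: compactness and continuity.} Keep all parameters fixed, and let $(f_j,\chi_j)\in\mathcal C$. Along a subsequence, $\chi_j$ converges in $C^1(\overline B)$, and $\Phi_j$ converges weakly in $H^4$ and strongly in $H^3$. Hence $\bm b_j$ converges uniformly and $\zeta_j$ converges in $H^1(B)$. The right-hand sides in \eqref{omega} converge weakly in $L^2(B)$, and so strongly in $H^{-1}(B)$. The boundary data converge in $H^{1/2}(\partial B)$.

The Lax--Milgram estimate shows that $\theta_j$ converges in $H^1(B)$. By \eqref{thetaeq}, it also converges in $H^2_{\rm loc}(D)$. Therefore $\chi_j'$ converges in $C^1(\overline B)$ and in $H^4(A_1)$. Formula \eqref{fprime} involves only the first and third derivatives of $\Phi$, so $f_j'$ converges in $L^2$. Thus $\mathcal T(\mathcal C)$ is relatively compact.

If $(f_j,\chi_j)\to(f,\chi)$, then $\Phi_j\to\kappa_0\varphi(f)$ by Lemma~\ref{inner}, and the same argument identifies the limit as $\mathcal T(f,\chi)$. Hence $\mathcal T$ is continuous. By Schauder's theorem it has a fixed point $(f,\chi)$.

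\emph{Step 4: the fixed point gives a steady flow.} Define
\[
\Psi=\varphi+\kappa\xi\quad\text{in }D,\qquad\Psi=\Phi+\xi\quad\text{in }B\setminus D .
\]
The two formulas agree near $\partial D$, where $\kappa=\kappa_0=1$. We have $\Psi=\varphi$ near $O$ and $\Psi\in H^4_{\rm loc}(B\setminus O)$. Since $z(f)$ vanishes in $D$, equation \eqref{innereq} gives $\N(\varphi)=f$ in $D\setminus O$. We check that $\N(\Psi)=0$ a.e.\ in $B\setminus O$.

On $A$, by \eqref{fprime},
\[
\N(\Psi)=\N(\Phi+\kappa\xi)=\N(\Phi)-f'=f-f'=0 .
\]
Outside $A$, the function $\kappa$ is locally equal to $0$ or to $1$. Where $\kappa=0$, we have $\Psi=\varphi$ and $f=0$. Where $\kappa=1$, we have $\Psi=\Phi+\chi+\psi_N$, so that
\[
\np\Psi=\bm b+\bm\sigma_N,\qquad\Delta\Psi=\zeta+\theta=\omega .
\]
There \eqref{omega} and \eqref{fprime} yield
\[
\N(\Psi)=1_D\big(\Delta^2\Phi-\np(\Phi+\chi)\cdot\nabla\Delta\Phi\big)=1_D(f-f')=0 .
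\]

Now let $\eta$ be a test function in \eqref{weak} with $G=B$. Take a smooth cutoff $\eta_0$ that equals $1$ near $O$ and is supported in the interior of $\{\kappa=0\}$. Then $\eta_0\eta\in V$, and on its support $\Psi=\varphi$ and $f=z(f)=0$. Hence $\langle\N(\Psi),\eta_0\eta\rangle=0$ by \eqref{innereq}. The remainder $(1-\eta_0)\eta$ has compact support in $B\setminus O$, where $\N(\Psi)=0$. Thus $\bm y=\np\Psi$ is a steady flow in $B$ past $O$.

Finally, \eqref{innerest} and \eqref{xi} give
\[
\|\bm y-\bm y_d\|_{\bm H^1(K')}\leqslant C\big(\|\varphi-\psi_d\|_{H^2(U)}+\|\kappa\xi\|_{H^2(A_1)}\big)\leqslant C(r+\delta).
\]
This is less than $\varepsilon$ if $r$ and $\delta$ are small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $\varepsilon>0$ and $R$ with $\overline D\subset B_R$. Proposition~\ref{bounded} gives a steady flow $\bm y^0$ in $B_{R+1}$ past $O$ with $\|\bm y^0-\bm y_d\|_{\bm H^1(K')}<\varepsilon/2$. For $j\geqslant1$, apply the proposition to the target $\bm y^{j-1}$ and the compact set $\overline{B_{R+j-1}}$. We obtain steady flows $\bm y^j$ in $B_{R+j+1}$ past $O$ with
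\[
\|\bm y^j-\bm y^{j-1}\|_{\bm H^1(B_{R+j-1})}<2^{-j-1}\varepsilon .
\]
They converge in $\bm H^1_{\rm loc}(\R^2)$ to a steady flow past $O$, which is within $\varepsilon$ of $\bm y_d$ in $\bm H^1(K')$. The $C^k$ convergence follows from the interior estimates recalled in Section~\ref{S2}.
\end{proof}

As for holomorphic functions, the condition on $K$ cannot be dropped.

\begin{proposition}
If $K$ is compact and $\R^2\setminus K$ is not connected, there is a steady flow near $K$ that is not a limit of steady flows in $\R^2$, in the sense of uniform convergence on $K$ of the velocity and its gradient.
\end{proposition}

\begin{proof}
Let $H$ be a bounded component of $\R^2\setminus K$, and let $x_*\in H$. Consider the potential flow $\bm y_d=\nabla\log|x-x_*|$. Suppose that steady flows $\bm y_j$ in $\R^2$ approximate it on $K\supset\partial H$.

Their vorticities $\omega_j$ satisfy $\Delta\omega_j=\bm y_j\cdot\nabla\omega_j$ and tend to zero uniformly on $\partial H$. By the maximum principle they tend to zero uniformly in $H$. Hence
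\[
\bm w_j=\np\big((2\pi)^{-1}\log|\cdot|*(1_H\omega_j)\big)\to\bm 0\qquad\text{uniformly on }\overline H .
\]
The field $\bm y_j-\bm w_j$ is divergence-free and curl-free in $H$. Its complex conjugate $F_j$ is therefore holomorphic in $H$ and continuous on $\overline H$. Now $(x-x_*)F_j(x)-1$ tends to zero uniformly on $\partial H$, but it equals $-1$ at $x_*$. This contradicts the maximum modulus principle.
\end{proof}

\section{Dirichlet boundary control}\label{S6}

We return to \eqref{state} and answer (Q2). The uncontrolled wall is treated as part of an obstacle.

\begin{theorem}\label{control}
Let $\Omega\subset\R^2$ be a bounded Lipschitz domain, and let $\Gamma_c$ be a nonempty relatively open subset of the outer component of $\partial\Omega$. Let $K\subset\Omega$ be compact with $\Omega\setminus K$ connected, and let $\bm y_d$ be a steady flow in a neighborhood of $K$.

For every $\varepsilon>0$ and $k\in\mathbb N$ there exist a control $\bm u\in\bm H^{1/2}(\partial\Omega)$ and a weak solution $\bm y\in\bm H^1(\Omega)$ of \eqref{state} such that
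\[
\bm u=\bm 0\ \text{ on }\partial\Omega\setminus\Gamma_c,\qquad\int_{\partial\Omega}\bm u\cdot\bm n=0,\qquad\|\bm y-\bm y_d\|_{C^k(K)}<\varepsilon .
\]
\end{theorem}

\begin{proof}
Choose an open disc $B_c$ centered on $\Gamma_c$ such that $\overline{B_c}\cap K=\emptyset$ and $\overline{B_c}\cap\partial\Omega\subset\Gamma_c$. Choose $R$ with $\overline\Omega\cup\overline{B_c}\subset B_R$. The disc $B_c$ meets the unbounded component of $\R^2\setminus\overline\Omega$. Hence there is a connected open set $H$, compactly contained in that component, which meets both $B_c$ and $\R^2\setminus\overline{B_R}$. Set
\[
O=\overline{B_R}\setminus(\Omega\cup B_c\cup H).
\]
The compact sets $O$ and $K$ are disjoint. Both $O$ and $O\cup K$ have connected complements, because $\Omega$ and $\Omega\setminus K$ are connected and meet $B_c$.

Take disjoint neighborhoods of $K$ and $O$, and define the target to be $\bm y_d$ in the first and $\bm 0$ in the second. This is a steady flow past $O$ near $O\cup K$. Theorem~\ref{main} gives a steady flow $\bm y$ in $\R^2$ past $O$ with $\|\bm y-\bm y_d\|_{C^k(K)}<\varepsilon$.

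Divergence-free fields in $\bm H^1_0(\Omega)$, extended by zero, are admissible test fields. Thus $\bm y|_\Omega$ is a weak solution of \eqref{state} with $\bm u=\bm y|_{\partial\Omega}$, and $\bm u$ has zero flux. Near each point of $\partial\Omega\setminus\overline{B_c}$, the exterior of $\Omega$ lies in $O$, where $\bm y$ vanishes. Hence $\bm u=\bm 0$ on $\partial\Omega\setminus\overline{B_c}$.
\end{proof}

We close with three consequences.

\begin{example}
Let $K$ be as in Theorem~\ref{control}, let $\bm y_*\in\bm L^2(K)$ be arbitrary, and let $\alpha>0$. Consider the tracking problem
\[
j(\alpha)=\inf\Big\{\frac12\|\bm y-\bm y_*\|_{\bm L^2(K)}^2+\frac\alpha2\|\bm u\|_{\bm H^{1/2}(\partial\Omega)}^2\Big\}.
\]
The infimum is taken over all pairs $(\bm y,\bm u)$ that satisfy \eqref{state} with $\bm u=\bm 0$ outside $\Gamma_c$. Let $\mathcal S(K)$ be the set of restrictions to $K$ of steady flows defined near $K$. As $\alpha\downarrow0$, $j(\alpha)$ decreases to the infimum of the tracking term. By Theorem~\ref{control},
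\[
\lim_{\alpha\downarrow0}j(\alpha)=\frac12\operatorname{dist}_{\bm L^2(K)}\big(\bm y_*,\mathcal S(K)\big)^2 .
\]
The limit depends neither on the container nor on the size and position of the actuator.
\end{example}

\begin{example}
Let $\bm y_*:\Omega\to\R^2$ be any measurable field, and let $\varepsilon>0$. There is a field that is constant on each of finitely many disjoint closed squares in $\Omega$ and approximates $\bm y_*$ in measure, with the squares covering as much of $\Omega$ as we wish. Constant fields are steady flows, and the squares do not disconnect $\Omega$. Hence there is a solution of \eqref{state}, controlled from $\Gamma_c$, with
\[
\big|\{x\in\Omega:\ |\bm y(x)-\bm y_*(x)|>\varepsilon\}\big|<\varepsilon .
\]
\end{example}

\begin{example}
There is a single steady flow in $\R^2$ whose translates are dense, in $\bm H^1_{\rm loc}$, among all steady flows in $\R^2$. This is the analogue of Birkhoff's universal entire function \cite{Birkhoff}.

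To construct it, let $(\bm z_j)$ be a sequence in which every member of a countable dense set of steady flows occurs infinitely often. Start from $\bm y^0=\bm 0$ and $R_0=1$. Given $\bm y^{j-1}$ and $R_{j-1}$, choose $x_j$ so that the closed discs $x_j+\overline{B_j}$ and $\overline{B_{R_{j-1}}}$ are disjoint. Choose $R_j$ so that $B_{R_j}$ contains both. By Theorem~\ref{main}, there is a steady flow $\bm y^j$ in $\R^2$ with
\[
\|\bm y^j-\bm y^{j-1}\|_{\bm H^1(B_{R_{j-1}})}+\|\bm y^j(\cdot+x_j)-\bm z_j\|_{\bm H^1(B_j)}<2^{-j}.
\]
The limit $\bm y$ is a steady flow and satisfies $\|\bm y(\cdot+x_j)-\bm z_j\|_{\bm H^1(B_j)}\leqslant2^{1-j}$.
\end{example}

\begin{thebibliography}{99}

\bibitem{AFL} A. Alarc\'on, F. Forstneri\v c, and F. J. L\'opez, \emph{Minimal Surfaces from a Complex Analytic Viewpoint}, Springer, 2021.

\bibitem{Bazant} M. Z. Bazant, Conformal mapping of some non-harmonic functions in transport theory, \emph{Proc. R. Soc. Lond. A} 460 (2004), 1433--1452.

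\bibitem{BKNR} H. Berestycki, A. Kiselev, A. Novikov, and L. Ryzhik, The explosion problem in a flow, \emph{J. Anal. Math.} 110 (2010), 31--65.

\bibitem{Birkhoff} G. D. Birkhoff, D\'emonstration d'un th\'eor\`eme \'el\'ementaire sur les fonctions enti\`eres, \emph{C. R. Acad. Sci. Paris} 189 (1929), 473--475.

\bibitem{Coron} J.-M. Coron, On the controllability of the 2-D incompressible Navier--Stokes equations with the Navier slip boundary conditions, \emph{ESAIM Control Optim. Calc. Var.} 1 (1996), 35--75.

\bibitem{CMS} J.-M. Coron, F. Marbach, and F. Sueur, Small-time global exact controllability of the Navier--Stokes equation with Navier slip-with-friction boundary conditions, \emph{J. Eur. Math. Soc.} 22 (2020), 1625--1673.

\bibitem{RK} J. C. de los Reyes and K. Kunisch, A semi-smooth Newton method for control constrained boundary optimal control of the Navier--Stokes equations, \emph{Nonlinear Anal.} 62 (2005), 1289--1316.

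\bibitem{Donaldson} S. K. Donaldson, The approximation of instantons, \emph{Geom. Funct. Anal.} 3 (1993), 179--200.

\bibitem{EP} A. Enciso and D. Peralta-Salas, Knots and links in steady solutions of the Euler equation, \emph{Ann. of Math.} 175 (2012), 345--367.

\bibitem{FL} C. Fabre and G. Lebeau, Prolongement unique des solutions de l'\'equation de Stokes, \emph{Comm. Partial Differential Equations} 21 (1996), 573--596.

\bibitem{Galdi} G. P. Galdi, \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations: Steady-State Problems}, 2nd ed., Springer, 2011.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

\bibitem{GH} O. Glass and T. Horsin, Lagrangian controllability at low Reynolds number, \emph{ESAIM Control Optim. Calc. Var.} 22 (2016), 1040--1053.

\bibitem{GHS} M. D. Gunzburger, L. S. Hou, and T. P. Svobodny, Analysis and finite element approximation of optimal control problems for the stationary Navier--Stokes equations with Dirichlet controls, \emph{RAIRO Mod\'el. Math. Anal. Num\'er.} 25 (1991), 711--748.

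\bibitem{JNS} D. Johansson, J. Nurminen, and M. Salo, Inverse problems for semilinear elliptic PDE with a general nonlinearity $a(x,u)$, preprint, 2023.

\bibitem{Keller} J. B. Keller, On solutions of $\Delta u=f(u)$, \emph{Comm. Pure Appl. Math.} 10 (1957), 503--510.

\bibitem{Lax} P. D. Lax, A stability theorem for solutions of abstract differential equations, and its application to the study of the local behavior of solutions of elliptic equations, \emph{Comm. Pure Appl. Math.} 9 (1956), 747--766.

\bibitem{Lions} J.-L. Lions, Exact controllability for distributed systems. Some trends and some problems, in \emph{Applied and Industrial Mathematics (Venice, 1989)}, Kluwer, 1991, 59--84.

\bibitem{Malgrange} B. Malgrange, Existence et approximation des solutions des \'equations aux d\'eriv\'ees partielles et des \'equations de convolution, \emph{Ann. Inst. Fourier} 6 (1956), 271--355.

\bibitem{Morrey} C. B. Morrey, \emph{Multiple Integrals in the Calculus of Variations}, Springer, 1966.

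\bibitem{Ransford} T. Ransford, \emph{Potential Theory in the Complex Plane}, Cambridge University Press, 1995.

\end{thebibliography}

\end{document}
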